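\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}

\begin{document}

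\title[Universal dynamics and invariant tori]{Universal dynamics and invariant tori\\ in quadratic 3D vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quadratic 3D vector fields, such as the R\"ossler System, can have periodic solutions, invariant tori and chaotic sets. We prove that they can reproduce any return map, with any accuracy. We give an explicit four-parameter family of quadratic vector fields with an invariant ellipsoid. For a residual subset of an open set of parameters, the Poincar\'e maps of a single member of the family are dense, in every $C^r$ topology, among the orientation-preserving embeddings of the disc in the plane. In particular, one quadratic vector field has normally hyperbolic invariant tori in every finite nesting pattern, together with infinitely many uniformly hyperbolic strange attractors. The proof does not use a computer.
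\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction and statement of the main results}

The simplest differential systems that can behave chaotically are the {\it quadratic 3D vector fields}. A standard example is the R\"ossler System \cite{Ro},
\begin{equation}\label{ros}
\dot x=-y-z,\qquad \dot y=x+ay,\qquad \dot z=bx-cz+xz.
\end{equation}
Behind the study of such examples lies a general question: {\it which dynamics can a quadratic 3D vector field have?}

This question has been approached one phenomenon at a time. In 1997, Zgliczy\'nski \cite{Zg} proved that the R\"ossler System has symbolic dynamics, and in 2002 Tucker \cite{Tu} established the existence of the Lorenz attractor. Both proofs are computer-assisted. In 2019, C\^andido, Novaes, and Valls \cite{CNV} used averaging theory to obtain periodic solutions and an invariant torus from the zero-Hopf equilibria of \eqref{ros}. In 2022, Novaes and Pereira \cite{NP} proposed a version of Hilbert's 16th Problem for tori. It asks for the supremum $N(m)$ of the number of isolated invariant tori of a 3D polynomial vector field of degree $m$, and for its analogue $N_h(m)$ for normally hyperbolic tori. In 2025, Arakaki, Gouveia, and Novaes \cite{AGN} proved that $N_h(2)\geq3$ and recorded the finiteness of these numbers as open. Higher dimensions were treated in 2026 in \cite{NP2}. For uniformly hyperbolic strange attractors, explicit non-autonomous models are available (see \cite{Ku}), but we know of no published quadratic 3D example.

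The notion of {\it universal dynamics} deals with all these phenomena at once. Roughly speaking, a system is universal when its return maps, in suitable coordinates, approximate every diffeomorphism of the disc. The notion goes back to Bonatti and D\'iaz \cite{BD} in the $C^1$ topology and to Turaev \cite{T03} in the smooth setting. Universal maps are generic in the area-preserving Newhouse domain \cite{GTS} and in the absolute Newhouse domain \cite{T15}, and there are conservatively universal Beltrami fields \cite{BFP}. See \cite{GM,MT} for recent developments. To the best of our knowledge, the published constructions need infinitely many parameters, or a number of them that grows with the accuracy. Therefore, they do not apply to polynomial vector fields of a fixed degree.

Here we prove that universal dynamics occurs in degree two. In the truncated normal form of the zero-Hopf bifurcation, the invariant torus can end on a heteroclinic cycle formed by a sphere and its axis (see \cite{GH}). We construct quadratic systems with an invariant ellipsoid and {\it two} such axes. The proof then has two ingredients.

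\smallskip

\noindent{\bf Free phases.} An orbit that passes a saddle-focus at distance $e^{-uT}$ from the ellipsoid turns by an angle proportional to $uT$. Following one axis multiplies $u$ by a number $\de_1>1$, and following the other multiplies it by $\de_2<1$. Along a long closed itinerary, the coefficients of $T$ in all these angles can be made rationally independent. By Kronecker's theorem, the single number $T$ then does the work of arbitrarily many parameters. A similar use of Kronecker's theorem underlies the universality of the Riemann zeta function \cite{Vo}.

\smallskip

\noindent{\bf Control of 2-jets.} We regard the angles as controls, and show that they produce every orientation-preserving 2-jet exactly. At a small scale, long compositions of maps with prescribed 2-jets approximate any embedding of the disc.

\smallskip

The rest of the paper has six sections. In Section \ref{sec:net}, we construct the heteroclinic network. In Section \ref{sec:poin}, we compute the Poincar\'e maps near it and prove that the phases are free. The control of 2-jets is established in Section \ref{sec:jets}, and universality is deduced in Section \ref{sec:univ}. Section \ref{sec:ex} gives the applications to invariant tori and strange attractors, and Section \ref{sec:dis} discusses the scope of the results.

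\bigskip

We now state the main results. Let $\D\subset\R^2$ be the closed unit disc, and let $X$ be a smooth vector field on $\R^3$. Let $\D'$ be a closed disc containing $\D$ in its interior, and let $\iota:\D'\to\R^3$ be a smooth embedding transverse to $X$. Suppose that every orbit starting in $\iota(\D)$ returns to $\iota(\D')$, and that its first return $\Pi$ lies in the interior. We then call $\iota^{-1}\circ\Pi\circ\iota:\D\to\R^2$ a {\it Poincar\'e map} of $X$. Following \cite{T15}, we say that $X$ is {\it universal} if, for every $r\geq 1$, every orientation-preserving smooth embedding $\D\to\R^2$ is a $C^r$ limit of Poincar\'e maps of $X$.

For $\mu=(a,b,\la,\ka)$ close to $\mu_*=(1,1,0,0)$, define
\[
k_1=1-\ka b,\qquad k_2=b-\ka,\qquad \ga=\frac{2(1-\ka^2)}{a},\qquad \ell=k_1x+k_2y,
\]
and let $X_\mu$ be the quadratic vector field
\begin{equation}\label{sys}
\begin{array}{l}
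\dot x=k_1z+(\ga+2+2\ka b)\,z(1-z)-x\ell+\la\big(\ka x(1-z)-yz\big),\vspace{0.2cm}\\
\dot y=k_2(1-z)+\big((\ga+2)b+2\ka\big)\,z(1-z)-y\ell+\la\big(x(1-z)-\ka yz\big),\vspace{0.2cm}\\
\dot z=a\big(byz-x(1-z)+\la xy\big).
\end{array}
\end{equation}
Also, define
\begin{equation}\label{F}
F=1-x^2+2\ka xy-y^2+\ga z(1-z).
\end{equation}

\begin{mtheorem}\label{tA}
Every neighborhood of $\mu_*$ contains a nonempty open set $\CP\subset\R^4$ such that $X_\mu$ is universal for all $\mu$ in a residual subset of $\CP$. The Poincar\'e maps can be taken inside the bounded invariant region $\{F>0\}$.
\end{mtheorem}

Neither the degree nor the dimension can be lowered. Theorem \ref{tA} will follow from Propositions \ref{p:real}, \ref{p:jets}, and \ref{p:approx} of Sections \ref{sec:poin}, \ref{sec:jets}, and \ref{sec:univ}, respectively.

\begin{mtheorem}\label{tB}
Let $\mu$ belong to the residual set of Theorem \ref{tA}.
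\begin{itemize}
\item[(i)] Take any finite family of disjoint circles in the plane, each labeled attracting or repelling. Then $X_\mu$ has normally hyperbolic invariant tori with these stabilities, which bound solid tori nested in the same way as the discs bounded by the circles. In particular, $N(m)=N_h(m)=\infty$ for every $m\geq2$.
\item[(ii)] $X_\mu$ has infinitely many uniformly hyperbolic strange attractors and infinitely many uniformly hyperbolic strange repellers.
\end{itemize}
\end{mtheorem}

Theorem \ref{tB} is proved in Section \ref{sec:ex}.

\section{The Heteroclinic Network}\label{sec:net}

In this section, we show that system \eqref{sys} has four saddle-foci on an invariant ellipsoid. They are joined by two chords and by four strips of orbits on the ellipsoid. We then define the set $\CP$.

\subsection{The Ellipsoid and the Chords}

Let $\Sigma=\{F=0\}$, and denote
\[
P_1=(-1,0,1),\quad Q_1=(1,0,1),\quad P_2=(0,-1,0),\quad Q_2=(0,1,0),
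\]
\[
d_1=a-1+\ka b,\qquad d_2=(a-1)b+\ka,\qquad \eta=\la\ka.
\]

\begin{proposition}\label{p:eq}
For $\mu$ near $\mu_*$, the ellipsoid $\Sigma$ is invariant, and the open segment $L_j$ from $P_j$ to $Q_j$ is an orbit contained in $\{F>0\}$. The eigenvalues are $2k_j$ and $-\al_{P_j}\pm i\omega_{P_j}$ at $P_j$, and they are $-2k_j$ and $\al_{Q_j}\pm i\omega_{Q_j}$ at $Q_j$. The four numbers $\omega$ are close to $2$, and
\begin{equation}\label{alpha}
2\al_{P_1}=d_1+\eta,\quad 2\al_{Q_1}=d_1-\eta,\quad 2\al_{P_2}=d_2-\eta,\quad 2\al_{Q_2}=d_2+\eta.
\end{equation}
For $\ka=0$, with the upper signs for $P_j$ and the lower signs for $Q_j$,
\begin{equation}\label{omega}
\begin{array}{l}
\omega_{P_1}^2,\ \omega_{Q_1}^2=a\la^2\mp(4a+2)b\la+(3a+2)b^2-(a+1)^2/4,\vspace{0.2cm}\\
\omega_{P_2}^2,\ \omega_{Q_2}^2=a\la^2\pm(4a+2)\la+3a+2-(a+1)^2b^2/4.
\end{array}
\end{equation}
\end{proposition}

\begin{proof}
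Using $k_1+\ka k_2=1-\ka^2$ and $k_2+\ka k_1=(1-\ka^2)b$, a direct expansion gives
\begin{equation}\label{cof}
\dot F=-2\ell F.
\end{equation}
Thus, $\Sigma$ is invariant. Let $\Omega$ be the area form on $\Sigma$ defined by $dF\wedge\Omega=dx\wedge dy\wedge dz$. The divergence of $X_\mu|_\Sigma$ with respect to $\Omega$ is
\begin{equation}\label{div}
D=\operatorname{div}X_\mu+2\ell=d_1x+d_2y+\eta(1-2z).
\end{equation}
The line $\{y=0,\,z=1\}$ is invariant, and on it $F=1-x^2$ and $\dot x=k_1(1-x^2)$. The line $\{x=z=0\}$ is invariant, and on it $F=1-y^2$ and $\dot y=k_2(1-y^2)$. This gives the real eigenvalues. The sum of the other two is the value of $D$.

For $\ka=0$, the normal variational equations along these lines, in the variables $(y,z-1)$ and $(x,z)$, have the matrices
\begin{equation}\label{M}
M_1(x)=\begin{pmatrix}-x&-(\ga+3)b-\la x\\ a(b+\la x)&ax\end{pmatrix},\quad
M_2(y)=\begin{pmatrix}-by&\ga+3-\la y\\ -a(1-\la y)&aby\end{pmatrix}.
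\end{equation}
Evaluating $\det M_j-(\tr M_j)^2/4$ at $\mp1$ gives \eqref{omega}. All four values equal $4$ at $\mu_*$. Hence, these eigenvalues are non-real near $\mu_*$, and \eqref{alpha} follows from \eqref{div}.
\end{proof}

For $E\in\{P_j,Q_j\}$, we denote
\[
\nu_E=\frac{\al_E}{2k_j},\qquad \varpi_E=\frac{\omega_E}{2k_j},\qquad\text{and}\qquad \de_j=\frac{\nu_{P_j}}{\nu_{Q_j}}.
\]
Thus,
\begin{equation}\label{delta}
\de_1=\frac{d_1+\eta}{d_1-\eta},\qquad \de_2=\frac{d_2-\eta}{d_2+\eta}.
\end{equation}

\subsection{The Flow on the Ellipsoid}

For $\ka=0$, we have $D=(a-1)\ell$. If also $a>1$, then $Q_1,Q_2$ are sources and $P_1,P_2$ are sinks of $X_\mu|_\Sigma$.

\begin{proposition}\label{p:sphere}
Let $\ka=0$ and let $(b,\la)$ be close to $(1,0)$. There are values $a>1$, arbitrarily close to $1$, for which the following holds. The flow on $\Sigma$ is Morse--Smale and has no periodic orbits. Its other equilibria are two saddles $S_\pm$ with $\pm\ell(S_\pm)>0$. For each $i,j\in\{1,2\}$, the orbits from $Q_i$ to $P_j$ fill one open strip, whose sides are broken orbits $Q_i\to S_+\to P_j$ and $Q_i\to S_-\to P_j$.
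\end{proposition}

\begin{proof}
{\it Step 1: the flow at $\mu_*$.} Take $s=x+y$, $u=x-y$, and $v=2z-1$. Then $\Sigma$ is the sphere $s^2+u^2+v^2=3$, $\Omega$ is a constant multiple of the usual area, and on $\Sigma$
\[
\dot s=u^2-v^2,\qquad \dot u=v-su,\qquad \dot v=sv-u.
\]
Up to a constant factor, this is the Hamiltonian vector field of $H=s+uv$. The function $H$ has six critical points, all non-degenerate. They are the maxima $Q_1,Q_2$, the minima $P_1,P_2$, and the saddles $S_\pm=(\pm\sqrt3,0,0)$. The symmetry $(u,v)\mapsto(-u,-v)$ exchanges the two maxima and also the two ascending directions at $S_+$. Hence, the two components of $\{H>\sqrt3\}$ merge at $S_+$. Therefore, for $|h|<\sqrt3$, the level $O_h=\{H=h\}$ is a single periodic orbit. Moreover,
\begin{equation}\label{pos}
\int_{\{H>h\}}s\,\Omega>0,\qquad |h|<\sqrt3.
\end{equation}
Indeed, by the reflection $s\mapsto-s$, this integral equals the integral of $s$ over the set $\{s>0,\ uv-s\leq h<uv+s\}$, which contains a neighborhood of $S_+$.

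For nearby $\mu$, we identify $\Sigma$ with this sphere, smoothly in $\mu$, so that the saddles remain at the poles. At $\mu_*$, the open meridian $\CT=\{v=0,\,u>0\}$ is transverse to the flow, and at its ends it is not tangent to an eigendirection. Thus, $\CT$ remains transverse for nearby $\mu$.

\smallskip

{\it Step 2: absence of cycles.} By a cycle we mean a Jordan curve that is either a periodic orbit or a coherently oriented union of saddles and separatrices. A cycle meets $\CT$ at most once. We claim that there are no cycles for $\mu$ near $\mu_*$ with $\ka=0$ and $a>1$.

Otherwise, there are cycles $\Gamma_n$ for such parameters $\mu_n\to\mu_*$. We may assume that they converge, in the Hausdorff metric, to a connected set $\Gamma$. Since $D=(a-1)\ell$, Stokes' theorem shows that $\ell\,\Omega$ has zero integral over each domain bounded by $\Gamma_n$.

Suppose that $\Gamma\subset\{|H|\geq\sqrt3\}$. Then $|s|\geq\sqrt3-3/2$ on $\Gamma$, so $\Gamma_n$ lies in a spherical cap on which $\ell$ does not vanish. This is impossible. Hence, $\Gamma$ meets some $O_h$. Then $\Gamma_n$ follows $O_h$ from $\CT$ back to $\CT$, and it must close after this turn. Thus, $\Gamma_n\to O_h$, which contradicts \eqref{pos}.

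\smallskip

{\it Step 3: a circle of crossing orbits.} Parametrize $\CT$ by $t=-s$. The return map $\Pi$ of $\CT$ is defined on $[-1,1]$. By Stokes' theorem and \eqref{pos}, it is the identity for $a=1$, and $\Pi(t)>t$ for $a>1$.

Let $a>1$. The orbit arc from $0$ to $\Pi(0)$ and the segment $[0,\Pi(0)]$ divide $\Sigma$ into two discs. One is negatively invariant and contains $Q_1,Q_2,S_+$. The other is positively invariant and contains $P_1,P_2,S_-$. By Step 2 and the Poincar\'e--Bendixson theorem, every limit set is an equilibrium. Consequently, every non-constant orbit crosses $[0,\Pi(0))$ exactly once, except for the stable separatrices of $S_+$ and the unstable separatrices of $S_-$.

Regard $[0,\Pi(0))$ as a circle. The two unstable separatrices of $S_+$ cut it into two open arcs. By connectedness, all orbits through one arc come from the same source, and both sources occur. In the same way, the two stable separatrices of $S_-$ cut the circle into an arc going to $P_1$ and an arc going to $P_2$. It remains to choose $a$ so that these two pairs of points are disjoint and alternate on the circle. Then there are no saddle connections, and the four resulting arcs give the four strips.

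\smallskip

{\it Step 4: choice of $a$.} Fix a small interval $(1,a_1]$. To an unstable separatrix of $S_+$ that crosses at $t\in[0,\Pi(0))$, assign the number $t/\Pi(0)$ minus the number of its earlier crossings with $\CT$. To a stable separatrix of $S_-$, assign $t/\Pi(0)$ plus the number of its later crossings. By transversality, these four numbers are continuous functions of $a$. As $a\to1$, the map $\Pi$ tends to the identity. Hence, the first two numbers tend to $-\infty$ and the other two tend to $+\infty$.

Arrange the integer translates of the first two numbers in an increasing sequence $(U_n)_{n\in\Z}$, and those of the other two in an increasing sequence $(V_n)_{n\in\Z}$. We take both sequences continuous in $a$, so that $U_{n+2}=U_n+1$ and $V_{n+2}=V_n+1$. Shift the indices so that $V_n<U_{n+1}$ for all $n$ when $a=a_1$. The sets
\[
\{a:\ U_n<V_n\text{ for all }n\}\qquad\text{and}\qquad\{a:\ V_n<U_{n+1}\text{ for all }n\}
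\]
are then nonempty and open in $(1,a_1]$.

These sets cover the interval. Otherwise, $V_i\leq U_i$ and $V_j\geq U_{j+1}$ for some $a$, $i$, and $j$. By periodicity, we may take $j\in\{i,i-1\}$. This gives $U_{i+1}\leq U_i$ or $V_i\leq V_{i-1}$, which is false. By connectedness, the two sets intersect, and at a common point the pairs alternate.
\end{proof}

\subsection{The Flow along the Chords}

Let $t\in(-1,1)$ denote the coordinate $x$ on $L_1$, or $y$ on $L_2$. The normal variational equation along $L_j$ is
\begin{equation}\label{fuchs}
k_j(1-t^2)\frac{d\xi}{dt}=M_j(t)\xi,
\end{equation}
where $M_j$ is affine in $t$. This is a Fuchsian system with singular points $-1$, $1$, and $\infty$. Omitting the index $j$, it has complex solutions
\[
\xi_P=(1+t)^{-\nu_P+i\varpi_P}\,{\bf v}_P(t),\qquad \xi_Q=(1-t)^{-\nu_Q-i\varpi_Q}\,{\bf v}_Q(t),
\]
where ${\bf v}_P$ and ${\bf v}_Q$ are holomorphic and nonzero at $-1$ and $1$, respectively. They can be chosen continuously in $\mu$. The relation $\operatorname{Re}(w\,\xi_P)=\operatorname{Re}\big((C_jw)\,\xi_Q\big)$ defines a real linear isomorphism $C_j$ of $\C$. Let $\sigma_j\geq1$ be the ratio of its singular values. It does not depend on the normalization of $\xi_P$ and $\xi_Q$, and it is continuous in $\mu$.

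\begin{proposition}\label{p:chord}
Let $a=1$ and $\ka=0$, let $b$ be close to $1$, and let $\la\neq0$ be small. Then $\sigma_1>1$ and $\sigma_2>1$.
\end{proposition}

\begin{proof}
If $\sigma_j=1$, then $\xi_P$ is a multiple of $\xi_Q$ or of $\overline{\xi_Q}$. Hence, it is an eigenvector of the monodromy along a loop that encloses both $-1$ and $1$. The eigenvalue has modulus $\exp\big(-2\pi(\varpi_P\mp\varpi_Q)\big)$. This is different from $1$, because $\omega_P\neq\omega_Q$ by \eqref{omega}.

On the other hand, the coefficient of $t$ in \eqref{M} has the real eigenvalues $\pm(k_j^2-\la^2)^{1/2}$. Thus, the exponents of \eqref{fuchs} at infinity are real, and both eigenvalues of this monodromy have modulus $1$. This is a contradiction.
\end{proof}

\subsection{Choice of the Parameters}\label{sec:par}

Fix $b\neq1$ close to $1$, and fix a small $\la>0$. Take $\ka=0$ and let $a\to1^+$. Then $\de_j=1$ and $\nu_{Q_j}\to0$, while $\sigma_j$ stays away from $1$ by Proposition \ref{p:chord}. Thus, we can choose $a>1$ for which the conclusion of Proposition \ref{p:sphere} holds and
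\begin{equation}\label{twist}
|\varpi_{P_j}\varpi_{Q_j}|\,(\sigma_j-\sigma_j^{-1})>2\nu_{Q_j}\big(|\varpi_{P_j}|\,\sigma_j+|\varpi_{Q_j}|\,\de_j\big),\qquad j=1,2.
\end{equation}
Near $(a,b,\la,0)$, the functions $(d_1,d_2,\eta,\la)$ are analytic coordinates, because $\la\neq0$ and $a\neq1$.

Take a small box around this point in these coordinates. On the box, we require \eqref{twist}, $d_j>|\eta|$, $\pm D(S_\pm)>0$, $\pm\ell(S_\pm)>0$, and the phase portrait of Proposition \ref{p:sphere}. The last requirement can be met because Morse--Smale flows are structurally stable (see \cite{PM}). We define $\CP$ as the part of the box where $\eta>0$. By \eqref{delta}, we have $\de_1>1>\de_2>0$ on $\CP$.

We call $\mu\in\CP$ {\it resonant} if the following two conditions hold:
\begin{itemize}
\item[{\bf R1.}] $\de_1=\tau^{m_0}$ and $\de_2=\tau^{-n_0}$ for some positive integers $m_0,n_0$ and some transcendental number $\tau>1$;
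\item[{\bf R2.}] $\varpi_{P_1},\varpi_{Q_1},\varpi_{P_2},\varpi_{Q_2}$ are linearly independent over the field $\Q(\tau)$.
\end{itemize}

\begin{proposition}\label{p:res}
Resonant parameters are dense in $\CP$.
\end{proposition}

\begin{proof}
For $\eta=0$, we have $\ka=0$, and $a,b$ do not depend on $\la$. For $b\neq1$, the four polynomials in $\la$ given by \eqref{omega} are distinct and have the same leading coefficient. Their discriminants are $(a+1)^2(4b^2+a)$ and $(a+1)^2(4+ab^2)$, so their roots are simple. Therefore, analytic continuation acts on their square roots by four distinct sign characters, and these square roots are linearly independent functions of $\la$.

Hence, the Wronskian in $\la$ of the four functions $\varpi_E$ is a nonzero analytic function on the box. For an open and dense set of triples $(d_1,d_2,\eta)$, these four functions of $\la$ are thus linearly independent over $\R$.

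By \eqref{delta}, the map $(d_1,d_2,\eta)\mapsto(\de_1,\de_2)$ is open for $\eta>0$. So, a dense set of these triples satisfies {\bf R1}. Fix one of them. There are countably many nontrivial relations with coefficients in $\Q(\tau)$, and each holds only for isolated values of $\la$. All other values of $\la$ satisfy {\bf R2}.
\end{proof}

\section{Poincar\'e Maps near the Network}\label{sec:poin}

In this section, we first compute the transition maps near the network, as is usual for cycles between saddle-foci (see \cite{By,LR}) and for networks with two-dimensional connections (see \cite{KL}). Then, we prove that arbitrary translations can be inserted between these maps. From now on, $r\geq1$ is fixed.

\subsection{Linearization and Transition Maps}

We use Sternberg's theorem with parameters.

\begin{theorem}[\cite{IY}]\label{t:IY}
Consider a smooth finite-parameter family of vector fields. Suppose that, at some parameter value, it has a hyperbolic equilibrium whose eigenvalues satisfy no relation $\la_i=\sum_l m_l\la_l$ with integers $m_l\geq0$ and $\sum_l m_l\geq2$. Then, for every finite $k$, the family is linearized by a change of coordinates of class $C^k$ in the point and the parameter, on some neighborhood of that equilibrium and that parameter value.
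\end{theorem}

The hypothesis holds at $E\in\{P_j,Q_j\}$ when $\nu_E$ is irrational. The four functions $\nu_E$ are analytic and non-constant, so they are all irrational on a dense subset of $\CP$. By Proposition \ref{p:res}, there is a dense set of resonant parameters $\mu_0\in\CP$ near which all four equilibria have linearizing charts of class $C^{r+4}$. We fix such a $\mu_0$.

In these charts, with coordinates $(w,Z)\in\C\times\R$, system \eqref{sys} becomes
\[
\begin{array}{lll}
\dot w=(-\al_{P_j}+i\omega_{P_j})w,&\dot Z=2k_jZ,&\text{near }P_j,\vspace{0.15cm}\\
\dot w=(\al_{Q_j}+i\omega_{Q_j})w,&\dot Z=-2k_jZ,&\text{near }Q_j.
\end{array}
\]
The ellipsoid is $\{Z=0\}$ and the chord is $\{w=0,\,Z>0\}$. After a rescaling, the charts contain $\{|w|\leq1,\,|Z|\leq1\}$.

On the {\it walls} $\{|w|=1,\,0<Z<1\}$, we use the coordinates $(\f,\zeta)=(\arg w,\log Z)$. On the {\it lids} $\{Z=1,\,0<|w|<1\}$, we use $(\psi,\rho)=(\arg w,\log|w|)$. Angles are lifted to $\R$ and are called horizontal coordinates. Replacing $w$ by $\overline w$ where necessary, we make $w$ agree with the orientation that the flow induces on each lid. This only changes the signs of some $\omega_E$ and $\varpi_E$, and it makes all the maps below orientation-preserving.

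\smallskip

{\it Passages near the saddle-foci.} Integrating the linear equations, we find that the maps from the wall to the lid of $P_j$, and from the lid to the wall of $Q_j$, are the linear maps
\begin{equation}\label{Lam}
\La_{P_j}=\begin{pmatrix}1&-\varpi_{P_j}\\0&\nu_{P_j}\end{pmatrix},\qquad
\La_{Q_j}=\begin{pmatrix}1&-\varpi_{Q_j}/\nu_{Q_j}\\0&1/\nu_{Q_j}\end{pmatrix}.
\end{equation}

{\it Passage along a chord.} The map between the lids of $P_j$ and $Q_j$ is $w\mapsto C_jw+\CO(|w|^2)$. Here, $C_j$ is the map defined by \eqref{fuchs}, up to similarities on both sides. In logarithmic coordinates, the passage is $\widehat C_j+\CO(e^\rho)$, where
\[
\widehat C_j(\psi,\rho)=\big(\chi(\psi),\,\rho+c(\psi)\big),\qquad C_je^{i\psi}=e^{c(\psi)+i\chi(\psi)}.
\]
Write $\sigma=\sigma_j$. Up to a shift of $\psi$, we have $1/\chi'=\sigma\cos^2\psi+\sigma^{-1}\sin^2\psi$, and $e^{2c}\chi'$ is constant. Consequently,
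\begin{equation}\label{chi}
\chi''=-2c'\chi',\qquad 1+c''+(c')^2=(\chi')^2,\qquad \max c'=-\min c'=\frac{\sigma-\sigma^{-1}}2.
\end{equation}
Moreover, $\chi'$ has the distinct extreme values $\sigma^{\pm1}$, and at its extrema $c'=0$ and $c''\neq0$.

\smallskip

{\it Passage along the ellipsoid.} Let $I_{ij}$ be the open interval of angles at which the strip from $Q_i$ to $P_j$ leaves the chart of $Q_i$. Since $\Sigma$ is invariant, the map from the wall of $Q_i$ to the wall of $P_j$ is $S_{ij}+\CO(e^\zeta)$ for $\f$ in compact subsets of $I_{ij}$, where
\[
S_{ij}(\f,\zeta)=\big(h(\f),\,\zeta+g(\f)\big),\qquad h'>0.
\]
The functions $h$ and $g$ are of class $C^{r+3}$ in $(\f,\mu)$. Both remainders, $\CO(e^\rho)$ and $\CO(e^\zeta)$, hold with $r$ derivatives, uniformly for $\mu$ near $\mu_0$.

By Liouville's formula and \eqref{cof},
\[
\log h'=\int D\,dt+\CO(1),\qquad g=-2\int\ell\,dt+\CO(1).
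\]
The integrals are taken along the orbit in $\Sigma$, and the errors are bounded on the whole interval $I_{ij}$. Near an end of $I_{ij}$, the orbit spends an unbounded time near one saddle and a bounded time elsewhere. Therefore,
\begin{equation}\label{ends}
h'\to\infty\ \text{ at the end given by }S_+,\qquad h'\to0\ \text{ and }\ g\to\infty\ \text{ at the end given by }S_-.
\end{equation}

\subsection{Free Phases}

For a map $\Phi$ defined near $(\theta,0)$, denote
\[
[\Phi]_\theta(\xi)=\Phi\big((\theta,0)+\xi\big)-\Phi(\theta,0).
\]
A {\it step of type $ij$} is a map
\begin{equation}\label{step}
f^{ij}_{\f,\psi}=\La_{Q_j}\circ[\widehat C_j]_\psi\circ\La_{P_j}\circ[S_{ij}]_\f,\qquad \f\in I_{ij},\ \psi\in\R,
\end{equation}
computed at $\mu=\mu_0$. Steps fix the origin.

A {\it closed word} is a composition of steps and arbitrary translations of $\R^2$, in which the steps have, in order, the types
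\begin{equation}\label{itin}
\underbrace{11,\ldots,11}_{n-1},\ 12,\ \underbrace{22,\ldots,22}_{m-1},\ 21,\qquad\text{where}\quad \de_1(\mu_0)^n\,\de_2(\mu_0)^m=1.
\end{equation}
The angles $\f,\psi$ may be different in each step. For any map $W$, we denote $W_\e(\xi)=\e^{-1}W(\e\xi)$.

\begin{proposition}\label{p:real}
Let $W$ be a closed word. Let $\e\operatorname{diam}\D'<2\pi$, and suppose that $W_\e$ is defined on $\D$ and maps it into the interior of $\D'$. Then $W_\e|_\D$ is a $C^r$ limit of Poincar\'e maps of vector fields $X_\mu$ with $\mu\to\mu_0$. The sections lie in $\{F>0\}$.
\end{proposition}

\begin{proof}
Let $i_lj_l$ be the type of the $l$-th step, for $l=1,\ldots,n+m$. Let $R_\theta$ denote the translation by $(\theta,0)$. For $\Theta=(\theta_l,\theta_l')_l\in\R^{2(n+m)}$, let $\mathcal M_{\mu,\Theta}$ be the composition, in order, of the maps
\[
R_{\theta'_l}\circ\La_{Q_{j_l}}\circ\widehat C_{j_l}\circ R_{\theta_l}\circ\La_{P_{j_l}}\circ S_{i_lj_l}.
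\]
As a map of the cylinder, it depends only on $\Theta$ modulo $2\pi$.

Vertical translations commute with $S_{ij}$ and $\widehat C_j$, and any translation can be moved across the linear maps \eqref{Lam}. Thus, we can move all the vertical translations in $W$ to the end. This gives $\theta_0$, $\beta$, and $\Theta^*$ such that
\begin{equation}\label{nf}
R_{\theta_0}\circ W\circ R_{-\theta_0}=\mathcal M_{\mu_0,\Theta^*}+(0,\beta).
\end{equation}

Now follow the orbits of $X_\mu$ that start on the wall of $Q_1$ with $\zeta=-T+\CO(1)$, for $T$ large. Define $u_1=1$ and $u_{l+1}=\de_{j_l}u_l$. Suppose that an orbit begins the $l$-th step with $\zeta=-u_lT+\CO(1)$. By \eqref{Lam}, the term $-u_lT$ produces a rotation by $\varpi_{P_{j_l}}u_lT$ before the chord and a rotation by $\varpi_{Q_{j_l}}\de_{j_l}u_lT$ after it. The step ends with $\zeta=-u_{l+1}T+\CO(1)$.

Denote
\[
{\bf e}(\mu)=\big(\varpi_{P_{j_l}}u_l,\ \varpi_{Q_{j_l}}\de_{j_l}u_l\big)_l,\qquad \Delta(\mu)=\de_1^n\de_2^m.
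\]
In the coordinates $(\f,\zeta+T)$, the map of the flow along the itinerary \eqref{itin} is
\begin{equation}\label{true}
\mathcal M_{\mu,\,T{\bf e}(\mu)}+\big(0,-(\Delta(\mu)-1)T\big)+o(1),\qquad T\to\infty.
\end{equation}
This holds in $C^r$, uniformly for $\mu$ near $\mu_0$, on bounded sets whose successive angles stay in fixed compact subsets of the intervals $I_{i_lj_l}$.

We claim that the components of ${\bf e}(\mu_0)$ are rationally independent. The values of $u_l$ are
\[
\begin{array}{ll}
1,\ \de_1,\ \ldots,\ \de_1^{n-2},\ \de_1^{-1}&\text{for }j_l=1,\vspace{0.15cm}\\
\de_1^{n-1},\ \de_1^{n-1}\de_2,\ \ldots,\ \de_1^{n-1}\de_2^{m-1}&\text{for }j_l=2.
\end{array}
\]
By {\bf R1}, each list consists of distinct powers of $\tau$. By {\bf R2}, a rational relation among the components splits into four relations, each among the entries of one list. These are trivial, because $\tau$ is transcendental. This proves the claim.

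Since $\Delta$ is a submersion, there is an analytic curve $\mu(t)$ with $\mu(0)=\mu_0$ and $\Delta(\mu(t))=1+t$. Take $\mu_T=\mu(-\beta/T)$. Then
\[
-(\Delta(\mu_T)-1)T=\beta,\qquad T{\bf e}(\mu_T)=T{\bf e}(\mu_0)-\beta\,({\bf e}\circ\mu)'(0)+\CO(1/T).
\]
By Kronecker's theorem, there is a sequence $T\to\infty$ along which $T{\bf e}(\mu_T)\to\Theta^*$ modulo $2\pi$. By induction on $l$, the orbits starting in $(\theta_0,-T)+\e\D$ follow the itinerary \eqref{itin} for large $T$ in this sequence. On this set, \eqref{true} converges in $C^r$ to \eqref{nf}.

Finally, take the section $\iota(\xi)=(\theta_0,-T)+\e\xi$, $\xi\in\D'$, in the wall of $Q_1$. The intermediate crossings of this wall occur at $\zeta=-\de_1^lT+\CO(1)$, with $1\leq l\leq n-1$. They miss $\iota(\D')$, so the map obtained is the first return to $\iota(\D')$. The embedding $\iota$ is of class $C^{r+4}$, and replacing it by a nearby smooth one changes the Poincar\'e map arbitrarily little in $C^r$.
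\end{proof}

\section{Control of 2-Jets}\label{sec:jets}

In this section, we show that each of the two cycles of the network generates all 2-jets. Fix $j\in\{1,2\}$. We omit this index, and we write $f_{\f,\psi}=f^{jj}_{\f,\psi}$ and $S=S_{jj}$. A {\it $j$-word} is a composition of such steps, without translations. Its {\it length} is the number of steps.

\subsection{Linear Parts}

The derivative of $f_{\f,\psi}$ at the origin is
\[
M(\f,\psi)=B(\psi)\begin{pmatrix}h'(\f)&0\\g'(\f)&1\end{pmatrix},\qquad B=\La_QK\La_P,\qquad K=\begin{pmatrix}\chi'(\psi)&0\\c'(\psi)&1\end{pmatrix}.
\]

\begin{proposition}\label{p:lin}
The semigroup $\CG$ generated by the matrices $M(\f,\psi)$ is $GL^+(2,\R)$.
\end{proposition}

\begin{proof}
{\it Step 1: an elliptic generator.} We have
\[
\tr M=B_{11}h'+B_{12}g'+B_{22},\qquad B_{12}=\frac{\varpi_P\varpi_Q}{\nu_Q}\,c'-\varpi_P\,\chi'-\varpi_Q\,\de.
\]
By \eqref{twist} and \eqref{chi}, the function $B_{12}$ takes both signs. By \eqref{ends}, there are points of the bounded interval $I_{jj}$ at which $h'$ is arbitrarily small and $|g'|$ is arbitrarily large. At a suitable such point $\f_0$, the trace of $M(\f_0,\psi)$ takes both signs as $\psi$ varies. Hence, some generator $E$ is conjugate to a positive multiple of a rotation by an angle that is an irrational multiple of $\pi$.

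\smallskip

{\it Step 2: $\CG$ has nonempty interior.} We use a maximal rank argument from control theory (see \cite{JS}). For a product $A=M(\f_n,\psi_n)\cdots M(\f_1,\psi_1)$, let $\mathfrak l$ be the span of the matrices $A^{-1}\p A/\p\psi_l$. Choose a product for which $\dim\mathfrak l$ is maximal. Adding factors on the left can only enlarge $\mathfrak l$, so it leaves $\mathfrak l$ unchanged. Adding the factors $M(\f_0,\psi)E^p$, we find that $A\,\mathfrak l\,A^{-1}$ contains
\[
E^{-p}\,\big(M^{-1}\p_\psi M\big)(\f_0,\psi)\,E^p\qquad\text{for all }p\geq0\text{ and }\psi\in\R.
\]
The matrix $(M^{-1}\p_\psi M)(\f_0,\psi)$ is conjugate, by a matrix independent of $\psi$, to
\[
K^{-1}K'=\begin{pmatrix}-2c'&0\\c''+2(c')^2&0\end{pmatrix}.
\]
This is a nonzero nilpotent matrix at an extremum of $\chi'$, and it has nonzero trace where $c'\neq0$. The conjugates of a nonzero nilpotent matrix by the powers of an irrational rotation span $\mathfrak{sl}(2,\R)$. Thus, $\dim\mathfrak l=4$, and $A$ is an interior point of $\CG$.

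\smallskip

{\it Step 3: the projection to $SL(2,\R)$.} Denote $\overline A=A/\sqrt{\det A}$, and let $\overline\CG$ be the image of $\CG$. The positive powers of $\overline E$ are dense in a circle group, which contains $-I$. This circle therefore contains an element $R$ with $\tr(R\overline A)=0$. So, some $\overline E^{\,p}\overline A$ is an elliptic interior point of $\overline\CG$. Near it there is an interior point of finite order. Hence, $I$ is an interior point, and $\overline\CG=SL(2,\R)$ by connectedness.

\smallskip

{\it Step 4: the scalars.} The interior of $\CG$ is an ideal of $\CG$, so it also projects onto $SL(2,\R)$. In particular, $\CG$ contains an interval of positive scalar matrices. Moreover, by compactness, there is $t_0>1$ such that every rotation $R$ has a multiple $tR\in\CG$ with $t_0^{-1}\leq t\leq t_0$.

For a generator $M$ and $p\geq1$, choose a rotation $R$ with $\tr(M^pR)=0$. Then
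\[
(M^p\,tR)^4=t^4(\det M)^{2p}\,I\in\CG.
\]
By \eqref{ends}, $\det M=\de\chi'h'$ takes values on both sides of $1$. Taking $p$ large, we obtain positive scalars in $\CG$ on both sides of $1$. A subsemigroup of $(0,\infty)$ with such elements and with nonempty interior is the whole group. Together with Step 3, this concludes the proof.
\end{proof}

\subsection{Quadratic Parts}

Let $\CV_n$ be the space of homogeneous polynomial vector fields of degree $n$ on $\R^2$. For $n\geq2$, we have the classical decomposition
\begin{equation}\label{dec}
\CV_n=\CV_n^{0}\oplus\CV_n^{1}.
\end{equation}
Here, $\CV_n^0$ consists of the divergence-free fields, and $\CV_n^1$ consists of the polynomial multiples of the radial field. They are irreducible representations of $SL(2,\R)$, of dimensions $n+2$ and $n$. Hence, they are the only nontrivial proper invariant subspaces.

Let $\CJ$ be the group of 2-jets of orientation-preserving local diffeomorphisms that fix the origin. We write $(A,q)$ for the jet $\xi\mapsto A\xi+q(\xi)$, where $q\in\CV_2$. A $j$-word is {\it neutral} if its 2-jet is $(I,0)$.

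\begin{proposition}\label{p:jets}
Every element of $\CJ$ is the 2-jet of a $j$-word. Moreover, there are finitely many neutral $j$-words whose lengths have greatest common divisor $1$.
\end{proposition}

\begin{proof}
Let $\CS\subset\CJ$ be the semigroup of 2-jets of $j$-words.

\smallskip

{\it Step 1: $\CS$ is a group.} Every jet $(-I,q)$ is an involution, because $q$ is even. Given $f\in\CS$, Proposition \ref{p:lin} provides $\tilde f\in\CS$ such that $f\tilde f$ has linear part $-I$. Then $f^{-1}=\tilde ff\tilde f\in\CS$.

\smallskip

{\it Step 2: reduction to two cases.} The set $\CW=\{q:(I,q)\in\CS\}$ is an additive subgroup of $\CV_2$. By Proposition \ref{p:lin}, it is invariant under conjugation by $GL^+(2,\R)$. Since this group contains the homotheties, $\CW$ is an invariant subspace. To obtain $\CS=\CJ$, we must exclude the cases $\CW\subset\CV_2^0$ and $\CW\subset\CV_2^1$.

Choose $(-I,q_0)\in\CS$. In the coordinates $\xi-q_0(\xi)/2$, this jet becomes $(-I,0)$, and $\CW$ does not change. If $(A,q)\in\CS$ in these coordinates, then conjugation by $(-I,0)$ gives $(A,-q)\in\CS$. Hence, $A^{-1}q\in\CW$. In each case, it follows that $\CS$ preserves a geometric object $\mathfrak s$ at the origin.
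\begin{itemize}
\item If $\CW\subset\CV_2^0$, then the Jacobian of every element of $\CS$ has zero differential in these coordinates. So, $\CS$ preserves the 1-jet of an area form, up to constant factors.
\item If $\CW\subset\CV_2^1$, then every element of $\CS$ is the 2-jet of a projective map in these coordinates. So, $\CS$ preserves the family of 2-jets of the lines through the origin, regarded as unparametrized curves.
\end{itemize}
We return to the original coordinates. Since each $f_{\f,\psi}$ preserves $\mathfrak s$, we have
\[
\La_P[S]_\f\,\mathfrak s=[\widehat C]_\psi^{-1}\La_Q^{-1}\mathfrak s.
\]
The left side does not depend on $\psi$, and the right side does not depend on $\f$. Thus, both are equal to a fixed object $\mathfrak t$. Denoting $\tilde{\mathfrak t}=\La_Q^{-1}\mathfrak s$, we get
\begin{equation}\label{inv}
[\widehat C]_\psi\,\mathfrak t=\tilde{\mathfrak t}\quad\text{for all }\psi,\qquad [S]_\f\,\mathfrak s=\La_P^{-1}\mathfrak t\quad\text{for all }\f.
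\end{equation}

{\it Step 3: there is no invariant area.} Represent the 1-jet of $e^{\beta_1\xi_1+\beta_2\xi_2}d\xi_1\wedge d\xi_2$ by $(\beta_1,\beta_2)$. By \eqref{chi}, the pullback of $\tilde{\mathfrak t}=(\beta_1,\beta_2)$ by $[\widehat C]_\psi$ is
\[
\big(\beta_1\chi'+(\beta_2-2)c',\ \beta_2\big).
\]
This must be independent of $\psi$. Comparing the two extrema of $\chi'$ gives $\beta_1=0$, and then $\beta_2=2$. Thus, $\mathfrak t=\tilde{\mathfrak t}=(0,2)$. By \eqref{Lam},
\[
\mathfrak s=(0,2\nu_Q),\qquad \La_P^{-1}\mathfrak t=(0,2\nu_P).
\]
The map $[S]_\f$ does not change the second component. Hence, $\nu_P=\nu_Q$, which contradicts $\de\neq1$.

\smallskip

{\it Step 4: there is no invariant family of lines.} In any coordinates, such a family consists of the curves $t\mapsto tv+t^2q(v)$, $v\neq0$, for some $q\in\CV_2$. Write the member of slope $p$ as a graph $\xi_2(\xi_1)$. Its second derivative is a polynomial in $p$ of degree at most $3$. We write this polynomial as $1+p^2+Y(p)$ for $\mathfrak t$, and as $1+p^2+\widetilde Y(p)$ for $\tilde{\mathfrak t}$.

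The map $\widehat C$ sends a graph $\rho(\psi)$ to a graph $\tilde\rho$ with slope $\tilde\rho'=(\rho'+c')/\chi'$. By \eqref{chi},
\[
\tilde\rho''-1-(\tilde\rho')^2=\frac{\rho''-1-(\rho')^2}{(\chi')^2}.
\]
Thus, \eqref{inv} gives
\[
Y(p)=(\chi')^2\,\widetilde Y\Big(\frac{p+c'}{\chi'}\Big)\qquad\text{for all }p\text{ and }\psi.
\]
Write $\widetilde Y=\sum_{l=0}^3y_lp^l$, and compare the coefficients of the powers of $p$. The function $y_3/\chi'$ is constant, so $y_3=0$. Next, $2y_2c'+y_1\chi'$ is constant, so $y_1=y_2=0$, as in Step 3. Finally, $y_0(\chi')^2$ is constant, so $y_0=0$. Hence, $Y=0$, and no non-vertical member of $\mathfrak t$ is straight.

On the other hand, let $\xi_1=\beta\xi_2^2$ be the vertical member of $\mathfrak s$. Its image by $[S]_\f$ is $\xi_1=h'(\f)\beta\xi_2^2$. Since $h'$ is not constant, \eqref{inv} forces $\beta=0$. So, $\La_P^{-1}\mathfrak t$ contains the vertical straight line. Its image by $\La_P$ is a straight member of $\mathfrak t$, which is not vertical because $\varpi_P\neq0$. This contradiction proves that $\CS=\CJ$.

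\smallskip

{\it Step 5: the lengths.} Let $d$ be the greatest common divisor of the lengths of all neutral $j$-words. Two $j$-words with the same jet become neutral after composition with the same $j$-word. Hence, the length modulo $d$ defines a homomorphism $\CJ\to\Z/d\Z$. This homomorphism is trivial, because $\CJ$ is generated by one-parameter subgroups. A single step has length $1$, so $d=1$. Finitely many neutral words already have this greatest common divisor.
\end{proof}

\section{Universal Dynamics}\label{sec:univ}

In this section, we first show that affine maps and flows of quadratic vector fields generate all embeddings of the disc, up to small errors. The argument is the standard one of Anders\'en--Lempert theory \cite{AL} (see also \cite{T03,T15}). Then, we obtain these maps as limits of rescaled words.

\subsection{Approximation by Quadratic Flows}

We use the convergence of Euler's method in the following form. It follows from the usual Gronwall estimate, applied to the equation and to its variational equations up to order $r$.

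\begin{lemma}\label{l:euler}
Let $V$ be a smooth vector field on $\R^2$. Suppose that
\[
\Psi_{N,l}=\mathrm{id}+\frac VN+o\Big(\frac1N\Big)\qquad\text{as }N\to\infty,
\]
in $C^r$ on each compact set, uniformly for $1\leq l\leq N$. Then $\Psi_{N,N}\circ\cdots\circ\Psi_{N,1}$ converges to the time-one map $\exp V$, in $C^r$, on each compact subset of the domain of $\exp V$.
\end{lemma}

We call a map {\it elementary} if it is a finite composition of orientation-preserving affine maps and maps $\exp q$ with $q\in\CV_2$.

\begin{proposition}\label{p:approx}
Every orientation-preserving smooth embedding $\Phi:\D\to\R^2$ is a $C^r$ limit of elementary maps defined on $\D$.
\end{proposition}

\begin{proof}
Let $\mathfrak g$ be the set of polynomial vector fields $V$ such that, for every $t\in\R$, the map $\exp(tV)$ is a $C^r$ limit of elementary maps on each compact subset of its domain. It contains $\CV_0$, $\CV_1$, and $\CV_2$, and it is closed under multiplication by scalars. Apply Lemma \ref{l:euler} to $\exp(V/N)\circ\exp(V'/N)$, and to the commutator of $\exp(V/\sqrt N)$ and $\exp(V'/\sqrt N)$. This shows that $\mathfrak g$ is a Lie algebra.

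For $n\geq2$, the span of $[\CV_2,\CV_n]$ is an invariant subspace of $\CV_{n+1}$. It contains the fields
\[
[\xi_1^2\p_2,\ \xi_2^n\p_1]=n\xi_1^2\xi_2^{n-1}\p_1-2\xi_1\xi_2^n\p_2,\qquad [\xi_1^2\p_2,\ \xi_2^n\p_2]=n\xi_1^2\xi_2^{n-1}\p_2.
\]
The first is nonzero and divergence-free, while the second has nonzero divergence. By \eqref{dec}, the span is $\CV_{n+1}$. By induction, $\mathfrak g$ contains all polynomial vector fields.

The maps $t\Phi(0)+(\Phi(t\xi)-\Phi(0))/t$, $0<t\leq1$, form an isotopy from the linear part of $\Phi$ to $\Phi$. Since $GL^+(2,\R)$ is connected, $\Phi$ is isotopic to the inclusion. Hence, it is the time-one map of a smooth, compactly supported, non-autonomous vector field. On a large disc, approximate this field in $C^r$ by one that is polynomial in $\xi$ and piecewise constant in time. The new time-one map is $C^r$-close to $\Phi$ on $\D$, and it is a finite composition of flows of elements of $\mathfrak g$.
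\end{proof}

\subsection{Proof of Theorem \ref{tA}}

Let $\mu_0$ be as in Section \ref{sec:poin}, and let $G$ be an elementary map defined on $\D$. For each small $\e>0$, we construct a closed word $W$, depending on $\e$, such that $W_\e\to G$ in $C^r(\D)$ as $\e\to0$.

If $f$ is a fixed step or $j$-word with 2-jet $(A,q)$, then
\begin{equation}\label{scale}
f_\e=A+\e q+\CO(\e^2)
\end{equation}
in $C^r$ on each compact set. We replace each factor of $G$ as follows, using Proposition \ref{p:jets}.
\begin{itemize}
\item A translation by $v$ is replaced by the translation by $\e v$.
\item A linear map $A$ is replaced by a $1$-word with 2-jet $(A,0)$.
\item A map $\exp q$ is replaced by $\lfloor1/\e\rfloor$ copies of a $1$-word with 2-jet $(I,q)$.
\end{itemize}
Call the result $\widetilde G$. It has $\CO(1/\e)$ steps, all of type $11$. By \eqref{scale} and Lemma \ref{l:euler}, we have $\widetilde G_\e\to G$ in $C^r(\D)$.

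Next, fix steps $f^{12}$ and $f^{21}$ of the indicated types. Fix also a $1$-word $f^0$ such that $f^{21}\circ f^{12}\circ f^0$ has linear part $I$. Define
\[
W=f^{21}\circ\mathcal N^2\circ f^{12}\circ f^0\circ\mathcal N^1\circ\widetilde G,
\]
where $\mathcal N^j$ is a composition of copies of the finitely many neutral $j$-words of Proposition \ref{p:jets}. Such a composition can have any sufficiently large length. Thus, we can choose $\mathcal N^1$ and $\mathcal N^2$, with lengths $\CO(1/\e)$, so that $W$ has the itinerary \eqref{itin} with $(n,m)$ a multiple of $(n_0,m_0)$. By {\bf R1}, $W$ is a closed word.

By \eqref{scale}, $\mathcal N^j_\e$ is a composition of $\CO(1/\e)$ maps of the form $\mathrm{id}+\CO(\e^2)$. It tends to the identity, by Lemma \ref{l:euler} with $V=0$. Therefore, $W_\e\to G$ in $C^r(\D)$. All the intermediate images of $\e\D$ stay within $\CO(\e)$ of the origin, and only finitely many different steps are used. So, $W_\e$ is indeed defined on $\D$ for small $\e$.

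Now let $\Phi:\D\to\R^2$ be an orientation-preserving smooth embedding. Let $\CP(\Phi,r)$ be the set of $\mu\in\CP$ for which $X_\mu$ has a Poincar\'e map, inside $\{F>0\}$, at $C^r$ distance less than $1/r$ from $\Phi$. This set is open, because a transverse first return to the interior of a section persists under perturbation.

By Proposition \ref{p:approx}, we can choose $G$ close to $\Phi$. We then fix $\e$ such that $W_\e$ is close to $G$, and we apply Proposition \ref{p:real}. This shows that $\mu_0$ lies in the closure of $\CP(\Phi,r)$. Since the parameters $\mu_0$ are dense in $\CP$, the set $\CP(\Phi,r)$ is dense.

Finally, take a sequence $(\Phi_i)$ that is dense, in the $C^\infty$ topology, among the orientation-preserving embeddings. The set $\bigcap_{i,r}\CP(\Phi_i,r)$ is residual in $\CP$, and $X_\mu$ is universal for every $\mu$ in it. \qed

\section{Examples}\label{sec:ex}

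We give two examples of target maps, which together prove Theorem \ref{tB}. In both, $X_\mu$ is universal.

\subsection{Example 1: Invariant Tori}

Place the given circles in the interior of $\D$. Near each circle, take tubular coordinates $(\theta,t)$ in which the circle is $\{t=0\}$. Consider there the vector field $-t\,\p_t$ or $t\,\p_t$, according to the label. Extend these fields to a vector field supported in the interior of $\D$, and let $\Phi$ be its time-one map. The circles are normally hyperbolic for $\Phi$.

By the persistence of normally hyperbolic manifolds \cite{Fe}, a Poincar\'e map of $X_\mu$ that is $C^1$-close to $\Phi$ has normally hyperbolic invariant curves near the circles, with the same stabilities. Each curve bounds an invariant disc. Since the map is a first return, the orbits through each disc fill an embedded solid torus, and inclusions and disjointness of the discs pass to these solid tori. Their boundaries are normally hyperbolic, hence isolated, invariant tori. The number of circles is arbitrary, so $X_\mu$ has infinitely many such tori. This proves statement (i).

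\subsection{Example 2: Hyperbolic Attractors}

Plykin \cite{Pl} constructed an embedding of a disc into its interior with a uniformly hyperbolic strange attractor. Passing to its square if necessary, we may assume that it preserves orientation. Given $N$, let $\Phi$ be an embedding of $\D$ that restricts to copies of this map on $N$ disjoint discs. Hyperbolic attractors are structurally stable. Hence, a Poincar\'e map close to $\Phi$ has $N$ of them, and their suspensions are distinct hyperbolic attractors of $X_\mu$. Copies of the inverse map give $N$ repellers in the same way. This proves statement (ii).

\section{Discussion}\label{sec:dis}

Theorem \ref{tA} shows that degree two imposes no robust restriction on the return maps of a three-dimensional flow. Any property that holds on a nonempty $C^r$-open set of orientation-preserving embeddings of the disc holds for a Poincar\'e map of a quadratic vector field. Moreover, one vector field serves for all such properties. Each individual property persists under all small perturbations of the vector field, so it also occurs on an open set of quadratic vector fields, and for some with rational coefficients.

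In particular, the degree bounds neither the number nor the nesting of invariant tori (Theorem \ref{tB}). The tori found in \cite{AGN,CNV} lie near a zero-Hopf equilibrium and are detected by a planar averaged system. The tori found here are long and thin, and they follow the heteroclinic network many times. Both cycles of the network are used. The inequality $\de_1>1$ gives each passage its own frequency, and the inequality $\de_2<1$ lets the orbit come back.

Our method has some limits. The universal parameters are obtained from Baire's theorem in a family with an invariant ellipsoid. We do not exhibit a numerical value, and we make no claim about their measure. The knot types of the tori are not controlled. Finally, the argument uses four saddle-foci, so it does not apply to the R\"ossler System \eqref{ros}, which has at most two isolated equilibria. Whether \eqref{ros} is universal for some parameter values remains open.

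\end{document}
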